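\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cl}{\operatorname{cl}}

\begin{document}

\title{A recursive distribution equation for the Brownian sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
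\maketitle

\begin{abstract}
\noindent We characterise the Brownian sphere, cut open along two geodesics, as the solution of a recursive distribution equation (RDE). The equation rescales three independent metric spaces, each with four geodesic sides, and glues them along these sides. Among laws whose diameter has tail $o(x^{-4})$, the fixpoint is unique up to a constant factor, and it attracts every law for which the difference of two adjacent side lengths is centred and non-degenerate. The initial spaces need not be surfaces, and the tail condition cannot be relaxed to $O(x^{-4})$. The proof also yields an invariance principle: i.i.d.\ compact metric spaces of this kind, glued along a uniform binary tree with $n$ leaves and rescaled by $n^{-1/4}$, converge to the Brownian sphere.
\end{abstract}

\section{Introduction}

The Brownian sphere, or Brownian map, plays the role for random surfaces that the Brownian Continuum Random Tree (BCRT) plays for random trees. It was introduced by Marckert and Mokkadem \cite{MM} and identified as the scaling limit of uniform quadrangulations by Le Gall \cite{LG13} and Miermont \cite{Mi}. It has since been obtained from many other families of planar maps; see \cite{St} for a recent account.

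For the BCRT, universality has a counterpart in terms of fixpoints. Aldous \cite{A94} showed that this tree splits into three independent rescaled copies of itself. Its law thus solves a \emph{recursive distribution equation} (RDE) in the sense of \cite{AB}. Albenque and Goldschmidt \cite{AG} proved that the RDE characterises the BCRT and that the fixpoint is attractive. Broutin and Sulzbach \cite{BS} treated general finite concatenations, and Chee, Rembart and Winkel \cite{CRW} treated countable ones, thereby characterising the stable trees. In all these equations the parts meet at single points. A distance in the whole space is then a sum of prescribed distances in the parts, and the analysis rests on a linear equation for one real random variable. A sphere can only be cut into parts along curves. Distances then become infima over paths, which choose where to cross the cuts.

In this paper, we establish such a theory for the Brownian sphere. Our building blocks are \emph{quadrilaterals}: arbitrary compact metric measure spaces that contain a simple closed curve made of four geodesics, where the two pairs of opposite sides have equal total length. We consider the RDE
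\begin{equation}\label{rde}
 Q\overset{d}{=}g(\chi;Q_0,Q_1,Q_2),
\end{equation}
where $Q_0,Q_1,Q_2$ are independent copies of $Q$, and $\chi$ is independent of them and consists of a ${\rm Dir}(\frac12,\frac12,\frac12)$ vector $(\xi_0,\xi_1,\xi_2)$ and an independent fair coin. The operator $g$ multiplies masses in $Q_i$ by $\xi_i$ and distances by $\xi_i^{1/4}$, joins the three spaces at a corner, and zips neighbouring sides together.

Theorem \ref{fix} shows that \eqref{rde} is solved by a quadrilateral $Q^*$ that becomes the Brownian sphere when its own sides are zipped up. Our main result, Theorem \ref{main}, says that this solution is unique up to scale and attractive, under a tail condition on the diameter. It is a central limit theorem for metric spaces. One may start from Euclidean kites, from metric graphs, or from spaces of any dimension. The limit is always the Brownian sphere, and it remembers a single variance. Albenque and Goldschmidt were motivated by the prospect of a contraction method \cite{RR} for random trees. Theorem \ref{transfer} is a convergence criterion of this type for the Brownian sphere, and it gives the invariance principle of Theorem \ref{donsker}.

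Let us place these results in the literature. The space $Q^*$ is one of the quadrilaterals with geodesic sides of Bettinelli and Miermont \cite{BM}, with randomised parameters. Gluing along geodesics is central to their work and to \cite{LG13}. Given these ideas and Aldous's decomposition, it is not hard to see that $Q^*$ solves \eqref{rde}. The substance lies in uniqueness and attraction. Miller and Sheffield \cite{MS} have characterised the Brownian sphere by conditional independence properties, within a class of spaces that are assumed to be spheres. Their theorem does not concern attraction. Known convergence proofs typically identify the limiting metric through the invariance of the discrete model under re-rooting \cite{LG13}, or by comparison with a model already known to converge \cite{CLG,St}. The spaces considered here have in general neither this invariance nor a planar structure.

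The difficulty is to exclude that small shortcuts in the many parts add up to a large one. We first show that gluing contracts additive errors in a lower bound for the metric, at the price of a summable multiplicative loss. Next, a convexity argument recovers this loss, and shows that half of the Brownian metric on the parts produces the full Brownian metric on the whole. By homogeneity, any multiplicative constant in the lower bound, however small, can then be doubled until it equals one. Improving an optimal comparison constant is also the strategy of Gwynne and Miller \cite{GM21} for the Liouville metric, although the mechanism here is different. We rely on results about geodesics by Miermont \cite{Mi} and by Miller and Qian \cite{MQ}, so we do not obtain a new proof of the convergence of quadrangulations.

The paper is organised as follows. Section \ref{prelim} introduces quadrilaterals and recalls what we need about the Brownian sphere. In Section \ref{secrde}, we define the gluing operation and show that $Q^*$ is a fixpoint. Section \ref{secuniq} establishes uniqueness, attraction and the invariance principle.

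\section{Preliminaries}\label{prelim}

We introduce the state space of the RDE, the coding of trees by functions, and the Brownian sphere. The \emph{quotient} of a disjoint union of metric spaces by a relation always carries the largest pseudo-metric that is bounded by the given metrics and vanishes on related pairs. Points at distance zero are identified, and measures are pushed forward. Successive quotients may be taken in any order.

\subsection{Quadrilaterals and their topology}

Let $\bS=\bR/4\mathbb{Z}$. We call the arcs $[i,i+1]$, $0\le i\le3$, its \emph{sides}.

\begin{definition}[Quadrilateral]
A \emph{quadrilateral} $Q=(X,d,\mu,b)$ is a compact metric space $(X,d)$ with a finite Borel measure $\mu$ and an injective map $b\colon\bS\to X$, the \emph{boundary}, such that $b|_{[i,i+1]}$ is a constant-speed geodesic of length $\ell_i>0$ for each $i$, and
\[ \ell_0+\ell_2=\ell_1+\ell_3. \]
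The \emph{label function} $z\colon\bS\to\bR$ has $z(0)=0$ and is affine on the four sides, with increments $-\ell_0,\ell_1,-\ell_2,\ell_3$. The \emph{tilt} of $Q$ is $\Delta(Q)=z(2)=\ell_1-\ell_0$.
\end{definition}

We call $b(0)$ and $b(2)$ the \emph{tips} of $Q$. We write $d(r,r')$ for $d(b(r),b(r'))$. Throughout, $V$ denotes the absolute difference of labels, so that here $V(r,r')=|z(r)-z(r')|$. By the triangle inequality, the $1$-Lipschitz function $\min\{d(\cdot,b(1))-\ell_0,\,d(\cdot,b(3))-\ell_3\}$ takes the value $z(r)$ at $b(r)$. Hence
\begin{equation}\label{lip}
 d\ge V\ \text{ on }\bS^2,\qquad\text{with equality for two points of the same side.}
\end{equation}

Let $\bQ$ be the set of isometry classes of quadrilaterals of mass one. We equip it with the separable Gromov--Hausdorff--Prokhorov--uniform topology \cite{GM17}: two quadrilaterals are close if they can be embedded isometrically into one metric space so that the sets are Hausdorff-close, the measures Prokhorov-close and the boundaries uniformly close. We write $cQ$ when distances are multiplied by $c$, and $\xi\star Q$ when masses are multiplied by $\xi$ and distances by $\xi^{1/4}$.

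\subsection{Trees coded by functions}

A continuous function $f$ on a compact interval $J$ defines a pseudo-metric
\[ \delta_f(s,t)=f(s)+f(t)-2\min_{[s\wedge t,s\vee t]}f \]
and an $\bR$-tree $T_f=J/\{\delta_f=0\}$, rooted where $f$ is minimal. The \emph{base} of $T_f$ is the geodesic between the images of the endpoints of $J$. Along the base, $f$ first descends to its minimum and then ascends. The descending part is represented by the first hitting times of levels, and the ascending part by the last hitting times. If $J$ is a circle, we define $\delta_f(s,t)$ using the arc between $s$ and $t$ that gives the smaller value.

\begin{lemma}\label{coarse}
Divide an interval or circle $J$ into consecutive closed intervals $J_1,\ldots,J_k$. Parametrise the base of $T_{f|J_i}$ by $J_i$, and let $\bar f\colon J\to\bR$ record the values of $f$ along these bases. Then $T_f$ is the quotient of the disjoint union of the $T_{f|J_i}$ by the relation $\{\delta_{\bar f}=0\}$ on their bases. The union of these bases in $T_f$ is isometric to $T_{\bar f}$.
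\end{lemma}

\begin{proof}
Represent two base points by hitting times as above. The minimum of $f$ on an arc between them equals the minimum of $\bar f$ on the corresponding arc. So $\delta_f=\delta_{\bar f}$ on the bases, and the quotient metric is at least $\delta_f$. Conversely, consider an arc from $s\in J_i$ to $t\in J_j$ that leaves $J_i$. Descend from $s$ in $T_{f|J_i}$ to the lowest level met before the arc leaves $J_i$. This leads to a base point. Do the same from $t$, and join the two base points in $T_{\bar f}$. The resulting path has length at most $f(s)+f(t)$ minus twice the minimum of $f$ on the arc.
\end{proof}

\subsection{The Brownian sphere and its geodesics}

Let $\ee$ be a normalised Brownian excursion. Given $\ee$, let $Z$ be the continuous centred Gaussian process on $[0,1]$ with $Z_0=0$ and $\bE[(Z_s-Z_t)^2\mid\ee]=\delta_\ee(s,t)$. The variable $\sup|Z|$ has moments of all orders. Let $D^\circ$ be the pseudo-metric $\delta_Z$ on the circle $\bR/\mathbb{Z}$. The \emph{Brownian sphere} $\cM$ is the quotient of $([0,1],D^\circ)$ by $\{\delta_\ee=0\}$, with the image of Lebesgue measure as its mass measure. This measure has full support.

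\begin{proposition}\label{known}
The following statements hold almost surely.
\begin{enumerate}
\item[\rm(i)] The local minima of $Z$ are distinct, and no time is a one-sided local minimum of both $\ee$ and $Z$.
\item[\rm(ii)] Two times $s,t$ have the same image in $\cM$ only if $\delta_\ee(s,t)=0$ or $D^\circ(s,t)=0$. The function $Z-\min Z$ is the distance to a point $x_*\in\cM$.
\item[\rm(iii)] Two independent samples from the mass measure are joined by a unique geodesic $\gamma$. The set of $x\in\gamma$ such that every geodesic from $x$ to $x_*$ meets $\gamma$ only at $x$ has Hausdorff dimension less than one.
\item[\rm(iv)] For every geodesic $\gamma\colon[0,T]\to\cM$, all $0<s<t<T$ and $\varepsilon>0$, every geodesic with endpoints sufficiently close to $\gamma(s)$ and $\gamma(t)$ contains $\gamma([s+\varepsilon,t-\varepsilon])$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), see \cite[Lemmas 3.1 and 3.2]{LGP}. Part (ii) follows from \cite{LG07}, in particular Theorem 3.4 there, and (i). Part (iii) is in \cite[Section 2.3]{Mi}, and (iv) is \cite[Theorem 1.7]{MQ}.
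\end{proof}

\begin{corollary}\label{slope}
Almost surely, every unit-speed geodesic $\gamma$ in $\cM$ satisfies $|(Z\circ\gamma)'|=1$ almost everywhere.
\end{corollary}

\begin{proof}
By (iv), it suffices to consider the geodesics between the terms of an i.i.d.\ sequence of samples. By (iii) and (ii), for almost every $t$ there is $t'\ne t$ with $|Z(\gamma(t'))-Z(\gamma(t))|=|t'-t|$. The $1$-Lipschitz function $Z\circ\gamma$ is then affine with slope $\pm1$ between $t$ and $t'$.
\end{proof}

\subsection{Aldous's decomposition}\label{aldous}

Let $U,U'$ be independent uniform variables on $[0,1]$, independent of $(\ee,Z)$. The branch point of $0$, $U$ and $U'$ splits $T_\ee$ into three subtrees, which we number $0,1,2$ in this order. Subtree $0$ keeps its root and is marked at the branch point. Subtrees $1$ and $2$ are rooted at the branch point and marked at $U$ and $U'$. The \emph{split} $\chi$ consists of their masses $(\xi_0,\xi_1,\xi_2)$ and of the coin $\mathbf 1\{U'<U\}$. Rescale time, height and label increments in subtree $i$ by $\xi_i^{-1}$, $\xi_i^{-1/2}$ and $\xi_i^{-1/4}$.

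\begin{proposition}\label{decomp}
The three rescaled subtrees are coded by independent copies of $(\ee,Z,U)$, independent of $\chi$. The masses are ${\rm Dir}(\frac12,\frac12,\frac12)$ distributed, and the coin is fair and independent of them.
\end{proposition}

For the excursions this is Aldous's theorem \cite{A94}, see also \cite{CH}. The labels follow because their increments on the three subtrees are conditionally independent. We note that $\bE[\xi_i^q]=1/(2q+1)$ for $q\ge0$.

\section{An RDE for quadrilaterals from Aldous's decomposition}\label{secrde}

We define the gluing operation along a general tree, since this covers $g$ and all its iterates at once.

\subsection{Formal specification of the gluing operation}

A \emph{marked tree} $\bt$ is a finite plane tree whose vertices have degree one or three, with a root of degree one and one further marked leaf. Suppose that each edge $u$ carries a quadrilateral $Q_u$, with boundary parametrised by a copy $\bS_u$ of $\bS$. Let $P$ be the disjoint union of these circles.

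Walk around $\bt$, starting from the root. Run through $[0,2]\subset\bS_u$ when following $u$ away from the root, and through $[2,4]\subset\bS_u$ when coming back. Cutting this tour at the marked leaf gives two disjoint closed time intervals $I_{\rm L}$ and $I_{\rm R}$. Shift the label functions of the $Q_u$ so that they agree at the vertices of $\bt$ and vanish at the root. Let $f$ be the label along the tour, and consider $\delta_f$ on each of $I_{\rm L}$ and $I_{\rm R}$.

\begin{definition}[Gluing and closing]
The space $G(\bt;(Q_u))$ is the quotient of the disjoint union of the $Q_u$ in which the boundary points visited at times $s,t$ are identified whenever $\delta_f(s,t)=0$. Its boundary is the base of $T_{f|I_{\rm L}}$ followed by the base of $T_{f|I_{\rm R}}$. We set
\[ g(\chi;Q_0,Q_1,Q_2)=G(\bt;(\xi_i\star Q_i)_{0\le i\le2}), \]
where $\bt$ has three edges: edge $0$ at the root, edge $1$ at the marked leaf, and edge $2$ to the left or right of edge $1$ according to the coin. The \emph{closing} $\cl(Q)$ of a quadrilateral is its quotient by the relation $\{\delta_z=0\}$ on the circle $\bS$.
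\end{definition}

Making the same identifications in $P$ gives a finite metric graph $\Gamma$, the \emph{skeleton}. It consists of the two trees $T_{f|I_{\rm L}}$ and $T_{f|I_{\rm R}}$. Their leaves correspond to the visits of the tour to vertices of $\bt$, and leaves that correspond to the same vertex are identified. A \emph{ray} is the path from a leaf to the root in one of the two trees. Each side of each $Q_u$ lies in a ray, and each ray is a finite concatenation of segments of sides.

We will need to glue functions that are not metrics. A \emph{cost} on $Q_u$ is a continuous symmetric function $c_u$ on $\bS_u^2$ that satisfies \eqref{lip} in place of $d$. A \emph{chain} is a sequence $x_0,\ldots,x_k$ in $\Gamma$ in which each step is specified as one of the following.
\begin{itemize}
\item A \emph{vertical step} joins two points of one ray, and costs $V(x_{i-1},x_i)$.
\item A \emph{crossing of $u$} joins the images of two points $p,q\in\bS_u$, and costs $c_u(p,q)$.
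\end{itemize}
Let $Gc(x,y)$ be the infimum of the total costs of chains from $x$ to $y$. This is a pseudo-metric with $Gc\ge V$, and with $Gc\le\delta_f$ on each of the two trees. If the $c_u$ are the metrics $d_u$ of the $Q_u$, it is the metric of $G(\bt;(Q_u))$ on $\Gamma$. We call a chain \emph{reduced} if $x_i$ and $x_j$ do not lie on a common ray whenever $j>i+1$.

\begin{lemma}\label{chains}
\begin{enumerate}
\item[\rm(i)] The infimum defining $Gc$ may be restricted to chains without vertical steps. Alternatively, it may be restricted to reduced chains. A reduced chain crosses each edge at most seven times, and has fewer than $8N$ steps if $\bt$ has $N$ edges.
\item[\rm(ii)] The skeleton is mapped injectively into $G(\bt;(Q_u))$, and this space is a quadrilateral.
\item[\rm(iii)] Gluing is associative, both for quadrilaterals and for costs: if each edge of $\bt$ is replaced by a marked tree, one may glue first along these trees and then along $\bt$.
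\end{enumerate}
\end{lemma}

\begin{proof}
(i) A vertical step can be subdivided into crossings that run along sides. On the other hand, every step costs at least $V$. So if $x_i$ and $x_j$ lie on one ray, we can replace the steps between them by a single vertical step without increasing the cost. In a reduced chain, each ray contains $x_i$ for at most two indices $i$. The bounds follow because the image of $\bS_u$ is covered by four rays.

(ii) By (i) and compactness, the infimum is attained. Since each $d_u$ is a metric on $\bS_u$, a chain of cost zero is constant. The four new sides are rays, hence geodesics. The two bases contain no leaves other than their endpoints, so together they form a simple closed curve. The label returns to its initial value along this curve, which is the condition on the side lengths.

(iii) By Lemma \ref{coarse}, the two procedures make the same identifications. For costs, use chains without vertical steps.
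\end{proof}

The next lemma allows us to compare gluings with different side lengths. We regard $Gc$ as a function on $(P\sqcup\bS)^2$, where $\bS$ parametrises the new boundary.

\begin{lemma}\label{perturb}
For each $\bt$ there is a constant $C$ with the following property. Consider two families of quadrilaterals, with tour labels $f,f'$ and costs $(c_u),(c'_u)$. If $0<\lambda\le1$, $\varepsilon\ge0$ and $c'_u\ge\lambda(c_u-\varepsilon)$ for all $u$, then
\[ Gc'\ge\lambda\big(Gc-C\varepsilon-C\|f-f'\|_\infty\big)\qquad\text{on }(P\sqcup\bS)^2. \]
Moreover, gluing along $\bt$ is continuous, and $\cl$ is continuous for the Gromov--Hausdorff--Prokhorov topology on its range.
\end{lemma}

\begin{proof}
Two points of $P$ have the same image in the primed skeleton only if they are visited at times at $\delta_{f'}$-distance zero, or are tips at the same vertex of $\bt$. A reduced primed chain can therefore be rewritten, at the same cost, as a bounded number of moves in $P$ of three kinds: crossings, moves between tips at one vertex, and moves between two times in the same interval at cost $\delta_{f'}$. The $Gc$-distances spanned by such moves are at most $c'_u/\lambda+\varepsilon$, zero, and $\delta_{f'}+4\|f-f'\|_\infty$, respectively. This proves the inequality on $P^2$.

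In a tree with metric $\delta$, the distance from $x$ to the point of a segment $[A,B]$ at distance $l$ from $A$ is
\[ \max\{\delta(A,x)-l,\ \delta(x,B)-\delta(A,B)+l\}. \]
Tree distances and the new side lengths are Lipschitz functions of $f$. Hence a time that represents the boundary point $r\in\bS$ for $f'$ represents, for $f$, a point within tree distance $C\|f-f'\|_\infty$ of the boundary point $r$. This extends the inequality to $P\sqcup\bS$.

The glued distance between $x\in Q_u$ and $y\in Q_v$ is the infimum of $d_u(x,p)+Gd(p,q)+d_v(q,y)$ over $p\in\bS_u$ and $q\in\bS_v$, or $d_u(x,y)$ if $u=v$ and this is smaller. So continuity follows from the case $\lambda=1$. For the closing, the image of the boundary is covered by two rays, and the same argument applies.
\end{proof}

\subsection{First main result: the RDE satisfied by the Brownian quadrilateral}

Take disjoint copies $J_{\rm L}$ and $J_{\rm R}$ of $[0,U]$ and $[U,1]$. The \emph{Brownian quadrilateral} $Q^*$ is the quotient of $T_{Z|J_{\rm L}}\sqcup T_{Z|J_{\rm R}}$ by $\{\delta_\ee=0\}$, with the image of Lebesgue measure, and with the two bases as its boundary. We denote its metric by $D$. The label $Z$ is $1$-Lipschitz on $Q^*$, the tilt is $Z_U$, and $\diam Q^*\le8\sup|Z|$. The labels on the path from the root to $U$ in $T_\ee$ form a Brownian path, which goes strictly below both its end values. Thus the four side lengths are positive.

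\begin{theorem}\label{fix}
Almost surely, $Q^*$ is a quadrilateral and $\cl(Q^*)=\cM$. The law of $Q^*$ solves the RDE \eqref{rde}.
\end{theorem}

\begin{proof}
Gluing and closing make sense whether or not boundaries are injective, so we check injectivity last. Lemma \ref{coarse}, for the circle divided at $0$ and $U$, gives $\cl(Q^*)=\cM$. Now divide $J_{\rm L}$ and $J_{\rm R}$ at the three visits to the branch point of Section \ref{aldous}. This yields the left and right intervals of the three subtrees, in the order of the tour that defines $g$. The relation $\{\delta_\ee=0\}$ is generated by the corresponding relations in the subtrees and by the identification of three tips at the branch point. Lemma \ref{coarse} therefore gives $Q^*=g(\chi;Q^*_0,Q^*_1,Q^*_2)$, where $Q_i^*$ is built from the rescaled subtree $i$. Proposition \ref{decomp} yields \eqref{rde}.

Decompose subtree $0$ again, into subtrees $00$, $01$ and $02$. It suffices to prove that the boundary of $Q^*_{01}$ is injective. Represent two distinct boundary parameters by times $s,t$. A boundary point other than a tip is represented by a one-sided local minimum of $Z$. By Proposition \ref{known}(i), such a time is at positive $\delta_\ee$-distance from all other times. The two tips are also distinct in $T_\ee$. Hence $\delta_\ee(s,t)>0$.

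Let $E$ be the event that each of the subtrees $00$ and $1$ contains a label lower than all labels in subtree $01$. An arc between $s$ and $t$ either stays within one of the two intervals of subtree $01$, or contains all of subtree $00$ or all of subtree $1$. In the first case, $s$ and $t$ represent distinct points of one base. So $D^\circ(s,t)>0$ on $E$. By Proposition \ref{known}(ii), the two points are then distinct in $\cM$, and hence in $Q^*_{01}$.

Finally, fix all the rescaled subtrees, the coins, the first split, and the ratio of the masses of subtrees $00$ and $02$. Since side lengths are positive, $E$ occurs whenever the relative mass of subtree $01$ is small enough. This relative mass is independent of what we have fixed. Thus $\bP(E\mid Q^*_{01})>0$ a.s., and the boundary of $Q_{01}^*$ is a.s.\ injective.
\end{proof}

\section{Uniqueness and attraction for the RDE on $\bQ$}\label{secuniq}

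\subsection{Second main result: uniqueness, attraction and an invariance principle}

Let $\Phi(\eta)$ be the law of the right-hand side of \eqref{rde} when the $Q_i$ have law $\eta$. Let $\mathcal P_4$ be the set of laws on $\bQ$ for which
\[ x^4\,\bP(\diam Q>x)\to0\qquad\text{as }x\to\infty. \]
Put $\sigma_*^2=\bE[Z_U^2]=\sqrt{\pi/8}$, and denote the law of $(\sigma/\sigma_*)Q^*$ by $\eta^*_\sigma$.

\begin{theorem}\label{main}
Let $\eta\in\mathcal P_4$ have $\bE[\Delta]=0$ and $\bE[\Delta^2]=\sigma^2>0$. Then
\[ \Phi^n(\eta)\to\eta^*_\sigma\quad\text{weakly as }n\to\infty. \]
The closings converge in distribution to $(\sigma/\sigma_*)\cM$ in the Gromov--Hausdorff--Prokhorov topology. The fixpoints of $\Phi$ in $\mathcal P_4$ are exactly the laws $\eta^*_\sigma$, $\sigma>0$.
\end{theorem}

\begin{theorem}\label{donsker}
Let $\eta$ be as in Theorem \ref{main}. Glue i.i.d.\ quadrilaterals with law $\eta$ along an independent uniform marked tree with $n$ non-root leaves, and let $G_n$ be the result, with its mass normalised to one. Then
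\[ \frac{G_n}{\sigma(8n)^{1/4}}\overset{d}{\longrightarrow}Q^*\qquad\text{and}\qquad\frac{\cl(G_n)}{\sigma(8n)^{1/4}}\overset{d}{\longrightarrow}\cM. \]
\end{theorem}

For example, take a convex Euclidean kite whose side lengths are $(1,2,2,1)$ or $(2,1,1,2)$ with equal probability. We may equally take its boundary with the arc-length metric, or its product with any compact metric space. In each case $\sigma=1$, and the limit is the same.

\begin{remark}
The tail condition cannot be replaced by $O(x^{-4})$. Attach to the kite a massless segment of length $Y$, where $\bP(Y>x)=x^{-4}$ for $x\ge1$. A part of mass $\xi$ then carries a segment longer than one with probability $\xi$. After any number of iterations, there is thus a massless open ball of radius one with probability at least $1-1/e$. The measure on $Q^*$, however, has full support.
\end{remark}

Both theorems follow from a criterion for sequences that satisfy \eqref{rde} asymptotically.

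\medskip\noindent\textbf{Assumption (A).} The $\bQ$-valued random variables $Q_n$, $n\ge0$, satisfy
\[ Q_n\overset{d}{=}g\big(\chi^{(n)};Q^{0}_{I_0},Q^{1}_{I_1},Q^{2}_{I_2}\big),\qquad n\ge1. \]
Here the $(Q^i_k)_{k\ge0}$ are independent copies of the sequence, independent of the split $\chi^{(n)}$ and the indices $I_i=I_i^{(n)}\in\{0,\ldots,n-1\}$. As $n\to\infty$, we have $\chi^{(n)}\to\chi$ in distribution and $\min_iI_i\to\infty$ in probability.

\medskip
Under Assumption (A), we realise $Q_n$ by iterating the recursion until the indices reach zero. For fixed $m$, with probability tending to one, $m$ iterations are possible and divide $Q_n$ into $3^m$ rescaled quadrilaterals. We call these the \emph{cells} of depth $m$. Let $R_{n,m}$ be the largest of their diameters, each measured in the cell's own metric.

\begin{theorem}\label{transfer}
Suppose that Assumption {\rm(A)} holds, that $\Delta(Q_n)\to Z_U$ in distribution, and that
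\begin{equation}\label{mesh}
 \lim_{m\to\infty}\limsup_{n\to\infty}\bP(R_{n,m}>\varepsilon)=0\qquad\text{for all }\varepsilon>0.
\end{equation}
Then $Q_n\to Q^*$ in distribution.
\end{theorem}

We first work with $Q^*$ alone. We describe its cells (Section \ref{seccells}), show that gluing contracts additive errors (Section \ref{secstab}), and recover the full metric from a fraction of it (Section \ref{secrec}). We then prove Theorem \ref{transfer} (Section \ref{sectrans}) and verify its hypotheses (Section \ref{secend}).

\subsection{The cells of the Brownian quadrilateral}\label{seccells}

Iterating Aldous's decomposition gives splits $\chi_u$ and copies $Q^*_u$ of $Q^*$, indexed by the words $u\in\bU=\bigcup_{m\ge0}\{0,1,2\}^m$, with
\[ Q^*_u=g(\chi_u;Q^*_{u0},Q^*_{u1},Q^*_{u2}). \]
Let $\omega_u=(\chi_{uv},Q^*_{uv})_{v\in\bU}$ and $\cF_m=\sigma(\chi_v,|v|<m)$. The $\omega_u$, $|u|=m$, are i.i.d.\ and independent of $\cF_m$.

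Let $s_u^4$ be the mass of cell $u$, that is, the product of the Dirichlet factors along $u$. Then $Q^*$ is the gluing of the cells $s_u^4\star Q_u^*$, $|u|=m$, along a marked tree $\bt_m$, with skeleton $\Gamma_m$. We denote the metric of cell $u$ by $D_u$, so that $D\le D_u$. We have
\begin{equation}\label{sum8}
 \bE\sum_{|u|=m}s_u^8=(3/5)^m.
\end{equation}
In particular, the largest diameter $R_m$ of a cell of depth $m$ tends to zero a.s.

\begin{lemma}\label{cells}
The following statements hold almost surely.
\begin{enumerate}
\item[\rm(i)] For each $m$ there is $\rho_m>0$ such that a set of $D$-diameter less than $\rho_m$ meets the boundaries of at most three cells of depth $m$.
\item[\rm(ii)] The total variation of $Z$ along any geodesic in $Q^*$ equals the length of the geodesic.
\item[\rm(iii)] The path metric $D^{(m)}$ of the graph $\Gamma_m$ converges to $D$ uniformly on $\bS^2$.
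\end{enumerate}
\end{lemma}

\begin{proof}
(i) A vertex of $\bt_m$ belongs to at most three cells. The local minima of the tour label $f$ are local minima of $Z$, hence distinct. So any other point of $\Gamma_m$ is visited at most three times, and each visit belongs to one cell. By Lemma \ref{chains}(ii), no four cell boundaries have a common point in $Q^*$. These boundaries are finitely many compact sets, and the claim follows.

(ii) Let $\gamma$ be a unit-speed geodesic. All but countably many of the times that $\gamma$ spends on a given side of $Q^*$ are accumulation points of such times. By \eqref{lip}, $|(Z\circ\gamma)'|=1$ at those times whenever the derivative exists. Next, the closing identifies only boundary points. If $x$ is at distance $r>0$ from the boundary, the projection $Q^*\to\cM$ is therefore an isometry on the ball of radius $r/4$ around $x$. So Corollary \ref{slope} applies locally at all remaining times.

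(iii) Clearly $D^{(m)}\ge D$. The distance $D$ between two boundary points is an infimum of finite sums $\sum_{i\le k}\delta_Z(t_i,t_i')$, where $t_i,t_i'$ lie both in $J_{\rm L}$ or both in $J_{\rm R}$, and $\delta_\ee(t_i',t_{i+1})=0$. Fix such a sum, and move each time to an endpoint of a cell interval of depth $m$ that contains it. This displaces it by at most $2R_m$ for $\delta_Z$. By Lemma \ref{coarse}, the new terms, and the displacements of the first and last times, are lengths of paths in $\Gamma_m$. The times $t_i'$ and $t_{i+1}$ belong to the same cell or to cells with a common tip, so their new positions are joined in $\Gamma_m$ by a path of length at most $4R_m$. Thus $D^{(m)}$ exceeds the sum by at most $8kR_m$. This gives pointwise convergence. It is uniform because the $D^{(m)}$ are uniformly Lipschitz on $\bS^2$.
\end{proof}

\subsection{Contraction of additive errors}\label{secstab}

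We now study lower bounds for the metrics of the cells that hold up to random errors. The error in a cell may depend on that cell in any way.

\begin{definition}[Errors]\label{errors}
Non-negative random variables $e_u$, $|u|=m$, are \emph{errors of size $\theta$} if $\bE[e_u^8\mid\cF_m]\le\theta^8$ a.s., and each $e_u$ is a measurable function of the splits of the strict ancestors of $u$, of $\omega_u$, and of an auxiliary variable $\zeta_u$. The $\zeta_u$ are independent of each other and of $\omega_\emptyset$.
\end{definition}

For $a,\kappa\ge0$ with $a+\kappa\le1$, such errors define costs
\begin{equation}\label{costs}
 c_u=\max\{V,\ aV+\kappa D_u-s_ue_u\},\qquad|u|=m.
\end{equation}
For another such pair $(a',\kappa')$, we write
\[ (a,\kappa,\theta)\xrightarrow{\ m\ }(a',\kappa',\theta') \]
if, for all errors of size $\theta$ at depth $m$, the costs \eqref{costs} satisfy
\[ \Big\|\sup_{\bS^2}\,(a'V+\kappa'D-Gc)_+\Big\|_8\le\theta'. \]

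These relations can be composed, and the depths add. Indeed, take errors of size $\theta$ at depth $m'+m$ and a word $w$ of length $m'$. Given $\cF_{m'}$, the $e_{wv}$, $|v|=m$, are errors of size $\theta$ for the process $\omega_w$. The above supremum, computed in $Q_w^*$, therefore defines errors $e'_w$ of size $\theta'$. The cost obtained by gluing within cell $w$ is at least $\max\{V,a'V+\kappa'D_w-s_we'_w\}$, and Lemma \ref{chains}(iii) applies.

\begin{proposition}\label{stab}
There are constants $m_0$ and $K$ such that
\[ (a,\kappa,\theta)\xrightarrow{\ m_0\ }(a,\kappa-K\theta,\theta/2)\qquad\text{whenever }K\theta\le\kappa. \]
Consequently, if $2K\theta\le\kappa$, then $(a,\kappa,\theta)\xrightarrow{\,jm_0\,}(a,\kappa-2K\theta,2^{-j}\theta)$ for all $j\ge1$.
\end{proposition}

\begin{proof}
Choose $m_0$ with $21(3/5)^{m_0/8}\le1/4$, and put $N=7\cdot3^{m_0}$ and $\rho=\rho_{m_0}$. Let $Y_1\ge Y_2$ be the two largest of the numbers $s_ue_u$, $|u|=m_0$.

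Consider a reduced chain between boundary points $x,y$. Let $\Lambda\ge D(x,y)$ be its total cost when the metrics $D_u$ are used as costs. Its total cost for \eqref{costs} is at least
\[ aV(x,y)+\kappa\Lambda-\sum_{\text{crossings}}s_ue_u. \]
If $\Lambda<\rho$, the chain crosses at most three cells, each at most seven times. The sum is then at most $21Y_1$. If $\Lambda\ge\rho$, the sum is at most $7Y_1+NY_2$, and $\kappa\Lambda\ge(\kappa-K\theta)D(x,y)+K\theta\rho$. Together, the two cases give
\begin{equation}\label{twocases}
 Gc\ge aV+(\kappa-K\theta)D-21Y_1-(NY_2-K\theta\rho)_+.
\end{equation}

By \eqref{sum8}, $\bE[Y_1^8]\le(3/5)^{m_0}\theta^8$, so $\|21Y_1\|_8\le\theta/4$. The second largest error has twice as many moments. Indeed, the errors are independent given $\cF_{m_0}$, so
\[ \bE[Y_2^{16}]\le\sum_{u\ne v}\bE[e_u^8e_v^8]\le9^{m_0}\theta^{16}. \]
We may assume $\theta>0$. Then $Y=NY_2/\theta$ has $\|Y\|_{16}\le C$ for an absolute constant $C$. By the Cauchy--Schwarz and Markov inequalities,
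\[ \|(Y-K\rho)_+\|_8\le C\,\bP(Y>K\rho)^{1/16}\le C\Big(CK^{-1/2}+\bP(\rho<K^{-1/2})\Big)^{1/16}. \]
Since $\rho>0$ a.s., we can fix $K$, independently of $a,\kappa,\theta$ and the errors, so that the right-hand side is at most $1/4$. Now \eqref{twocases} proves the first claim. The second follows by composition.
\end{proof}

\subsection{Recovering the metric from half of it}\label{secrec}

Proposition \ref{stab} loses a little in $\kappa$. We next show that, at a large depth, part of the coefficient of $V$ can be exchanged for the same amount of the larger function $D$. For $a,\kappa>0$, let $H_m(x,y)$ be the infimum over chains in $\Gamma_m$ without vertical steps, when each crossing of $u$ is charged $aV+\kappa D_u$. For $h>0$, put
\[ W_{m,h}=\sup_{\bS^2}\big((a-h)V+(\kappa+h)D-H_m\big)_+. \]

\begin{lemma}\label{gain}
For fixed $a,\kappa>0$, we have $\|W_{m,h}\|_8/h\to0$ as $(m,h)\to(\infty,0)$.
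\end{lemma}

\begin{proof}
We have $H_m\ge aV+\kappa D$ by the triangle inequality, and
\[ W_{m,h}/h=\sup_{\bS^2}\Big(D-V-h^{-1}(H_m-aV-\kappa D)\Big)_+\le\diam Q^*. \]
So it suffices to prove a.s.\ convergence. Suppose that $W_{m,h}/h>\varepsilon>0$ along a sequence $(m,h)\to(\infty,0)$. Along a subsequence, there are then pairs of boundary points converging to some $(x,y)$, at which $D-V\ge\varepsilon$ and $H_m-aV-\kappa D\to0$.

Choose asymptotically optimal chains $(x_i)$ for these pairs. As both $a$ and $\kappa$ are positive,
\[ \sum_iD(x_{i-1},x_i)\to D(x,y)\qquad\text{and}\qquad\sum_iV(x_{i-1},x_i)\to V(x,y). \]
Each step has $D$-length at most $R_m\to0$. Parametrise the chains by cumulative $D$-length. By the first limit and compactness, a subsequence converges uniformly to a geodesic from $x$ to $y$. By the second limit, the total variation of $Z$ along this geodesic is at most $V(x,y)\le D(x,y)-\varepsilon$. This contradicts Lemma \ref{cells}(ii).
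\end{proof}

\begin{proposition}\label{restore}
Let $\theta_0=1/(8K)$. For every $\varepsilon>0$ there is $m\ge1$ such that
\[ (0,\tfrac12,\theta_0)\xrightarrow{\ m\ }(0,1,\varepsilon). \]
\end{proposition}

\begin{proof}
Let $\cA$ be the set of pairs $a,\kappa\ge0$ with $a+\kappa\le1$ such that, for every $\theta>0$, we have $(0,\frac12,\theta_0)\xrightarrow{\,jm_0\,}(a,\kappa,\theta)$ for all large $j$. This set is convex. It is closed because $\diam Q^*\in L^8$. It contains $(1,0)$ because $Gc\ge V$, and it contains $(0,\frac14)$ by Proposition \ref{stab}. We must show that $(0,1)\in\cA$.

Let $(a,\kappa)\in\cA$ with $a,\kappa>0$, and let $0<\varepsilon<1/(4K)$. By Lemma \ref{gain}, there are a multiple $m$ of $m_0$ and $h\in(0,a)$ with $\|W_{m,h}\|_8\le\varepsilon h$. For the costs \eqref{costs}, we have
\[ Gc\ge H_m-7\sum_{|u|=m}e_u. \]
To see this, take a reduced chain and subdivide its vertical steps into crossings along sides, which $H_m$ charges $(a+\kappa)V\le V$. Hence $(a,\kappa,\theta)\xrightarrow{\,m\,}(a-h,\kappa+h,2\varepsilon h)$ for sufficiently small $\theta$. Composing this with Proposition \ref{stab} gives
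\begin{equation}\label{move}
 \big(a-h,\ \kappa+(1-4K\varepsilon)h\big)\in\cA.
\end{equation}

Fix $\beta>0$, and let $(a,\kappa)$ maximise $a+\kappa+\beta\sqrt\kappa$ on $\cA$. Points close to $(1,0)$ on the segment towards $(0,\frac14)$ show that the maximum exceeds one. So $\kappa>0$. If also $a>0$, then moving to the point \eqref{move} increases the value by at least
\[ h\big(-4K\varepsilon+\beta(1-4K\varepsilon)/2\big), \]
which is positive for small $\varepsilon$. Therefore $a=0$ and $\kappa>1-\beta$. Letting $\beta\to0$ gives $(0,1)\in\cA$.
\end{proof}

\subsection{Doubling the lower bound and the proof of Theorem \ref{transfer}}\label{sectrans}

We now assume the hypotheses of Theorem \ref{transfer}, and write $d_n$ for the metric of $Q_n$. The \emph{profile} $\Pi_n$ lists, for each $u\in\bU$, the split and the four side lengths of the unit-mass quadrilateral at $u$ in the decomposition of $Q_n$. Undefined entries are given a fixed value. Profiles lie in a Polish product space. Let $\Pi^*$ be the profile of $Q^*$. By Lemma \ref{cells}(iii), $D|_{\bS^2}$ is a measurable function of $\Pi^*$.

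A sequence of couplings of $(Q_n,\Pi_n)$ with $\omega_\emptyset$ is called \emph{close} if the distance between $\Pi_n$ and $\Pi^*$ tends to zero in probability. For such a sequence, we put
\[ E_n(\lambda)=\Big\|\sup_{\bS^2}\,(D-d_n/\lambda)_+\Big\|_8,\qquad0<\lambda\le1. \]

\begin{lemma}\label{close}
Close sequences of couplings exist. For any two of them, the difference between the values of $E_n(\lambda)$ tends to zero, uniformly in $\lambda$.
\end{lemma}

\begin{proof}
For fixed $m$, the splits of depth less than $m$ and the tilts of the unit-mass quadrilaterals at depth $m$ converge jointly to their Brownian counterparts, by conditional independence. Hence so do the labels at the vertices of $\bt_m$. The side lengths of $Q_n$ are determined by its tilt and by the minima of the tour label on $I_{\rm L}$ and $I_{\rm R}$. These minima are within $R_{n,m}$ of the minima over visits to vertices. By \eqref{mesh}, the side lengths of $Q_n$ converge in distribution to those of $Q^*$. Apply this to the cells of depth $m$. Their side lengths and the earlier splits determine the earlier side lengths continuously. So $\Pi_n\to\Pi^*$ in distribution, and Skorokhod's representation provides close couplings.

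Given $\varepsilon>0$, choose a bounded continuous map $F$ from profiles to $C(\bS^2)$ such that $\|\sup_{\bS^2}|F(\Pi^*)-D|\|_8\le\varepsilon$. For any close sequence, $\sup_{\bS^2}|F(\Pi_n)-F(\Pi^*)|\to0$ in probability, and hence in $L^8$. Thus, uniformly in $\lambda$, $E_n(\lambda)$ is within $\varepsilon+o(1)$ of $\|\sup_{\bS^2}(F(\Pi_n)-d_n/\lambda)_+\|_8$. This quantity does not depend on the coupling.
\end{proof}

From now on, $E_n$ refers to one fixed close sequence.

\begin{lemma}\label{double}
For all $\varepsilon>0$ and $N\ge0$ there is $n_0$ such that, for all $n\ge n_0$ and $\lambda\in(0,1]$,
\[ \max_{N\le k<n}E_k(\lambda)\le\theta_0\qquad\Longrightarrow\qquad E_n(2\lambda\wedge1)\le\varepsilon. \]
\end{lemma}

\begin{proof}
Take $m$ from Proposition \ref{restore}, for $\varepsilon/2$. We construct a second coupling, starting from the Brownian process. For $|v|<m$, successively sample the split of $Q_n$ at $v$ and the indices of the children of $v$. Do this as a function of the index $I_v$ at $v$, the Brownian split $\chi_v$ and a new independent uniform variable, in such a way that the two splits become close in probability as $I_v\to\infty$. For $|u|=m$, sample the unit-mass quadrilateral at $u$ and its profile, given $\omega_u$, from the fixed coupling of index $I_u$, using an auxiliary variable $\zeta_u$. All these indices tend to infinity in probability. So the new sequence of couplings is close. It does not depend on $\lambda$.

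Let $\hat d_u$ and $\hat D_u$ be the metrics of the two unit-mass quadrilaterals at $u$. Put
\[ e_u=\sup_{\bS^2}\,(\hat D_u-\hat d_u/\lambda)_+ \]
if $I_u$ is defined and at least $N$, and $e_u=0$ otherwise. Given the uniform variables used for $|v|<m$, these are errors of size $\theta_0$, by the hypothesis on the $E_k$. The costs $c_u=\max\{V,D_u/2-s_ue_u\}$ therefore satisfy
\begin{equation}\label{half}
 \Big\|\sup_{\bS^2}\,(D-Gc)_+\Big\|_8\le\varepsilon/2.
\end{equation}

With probability tending to one, all indices at depth $m$ are at least $N$, and the two marked trees of depth $m$ agree. Work on this event, and use primes for the scale factors and labels of $Q_n$. Let $\lambda'=2\lambda\wedge1$. The metric $d_u=s_u'\hat d_u$ of cell $u$ of $Q_n$ satisfies
\begin{align*}
 d_u&\ge\lambda s'_u(\hat D_u-e_u)_+\ge\lambda's'_u(\hat D_u/2-e_u)_+,\\
 d_u&\ge V'\ge\lambda'\big(V-2\|f-f'\|_\infty\big).
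\end{align*}
Hence $d_u\ge\lambda'(c_u-\varepsilon_n)$, where
\[ \varepsilon_n=2\|f-f'\|_\infty+\max_{|u|=m}|s_u-s_u'|\diam Q_u^*. \]
The variable $\varepsilon_n$ does not depend on $\lambda$, and tends to zero in probability. Lemma \ref{perturb} gives $d_n/\lambda'\ge Gc-C\varepsilon_n$, with $C$ depending only on $m$. We always have $(D-d_n/\lambda')_+\le\diam Q^*$. So \eqref{half} and dominated convergence give
\[ \Big\|\sup_{\bS^2}\,(D-d_n/\lambda')_+\Big\|_8\le\varepsilon/2+o(1) \]
in the new coupling, uniformly in $\lambda$. Lemma \ref{close} transfers this bound to the fixed coupling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
Take $n_0$ from Lemma \ref{double}, for $\varepsilon=\theta_0$ and $N=0$. For fixed $k$, the function $d_k$ is a continuous metric on $\bS$, because the boundary of $Q_k$ is injective. By Dini's theorem and dominated convergence, $E_k(\lambda)\downarrow0$ as $\lambda\downarrow0$. Choose $\lambda$ with $E_k(\lambda)\le\theta_0$ for all $k<n_0$. Since $E_n$ is non-decreasing in $\lambda$, induction on $n$ gives $E_n(\lambda)\le\theta_0$ for all $n$, and $E_n(2\lambda\wedge1)\le\theta_0$ for $n\ge n_0$.

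Now apply Lemma \ref{double} with $N=n_0$ to double $\lambda$ again, and continue in this way. After finitely many applications, $E_n(1)\le\theta_0$ for all large $n$. One more application, with arbitrary $\varepsilon$, shows that $E_n(1)\to0$.

For the upper bound, $d_n$ is at most the path metric of the skeleton of depth $m$ of $Q_n$. This path metric is a continuous function of the profile, by Lemma \ref{perturb} with the arc-length metrics of the cell boundaries as costs. So its difference from $D^{(m)}$ tends to zero in probability. With Lemma \ref{cells}(iii), we obtain
\begin{equation}\label{bdry}
 \sup_{\bS^2}|d_n-D|\to0\quad\text{in probability.}
\end{equation}

Finally, fix any $m$ and use the coupling of depth $m$ constructed in the proof of Lemma \ref{double}. By \eqref{bdry} for the cells and Lemma \ref{perturb}, $d_n-D\to0$ in probability, uniformly on $(P\sqcup\bS)^2$. Put every point of a cell of $Q_n$ in correspondence with every point of the same cell of $Q^*$, and also match boundary points with equal parameters. The distortion is at most $2R_{n,m}+2R_m+o(1)$ in probability. The masses of the cells converge, so the two measures can be coupled on this correspondence up to a vanishing mass. Letting $n\to\infty$ and then $m\to\infty$ completes the proof.
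\end{proof}

\subsection{Attraction of the RDE and the proofs of Theorems \ref{main} and \ref{donsker}}\label{secend}

It remains to control tilts and diameters. Suppose that quadrilaterals of diameter at most $y$ are glued along a marked tree whose vertex labels lie in $[-x,x]$. Each point is within $y$ of a vertex. A ray of length at most $2x+y$ leads from there to $b(1)$ or $b(3)$, and these are within $x+y$ of $b(0)$. Hence
\begin{equation}\label{diam}
 \diam G(\bt;(Q_u))\le6(x+y).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
By scaling, assume $\sigma=\sigma_*$. Variables $Q_n\sim\Phi^n(\eta)$ satisfy Assumption (A) with $I_i=n-1$. We realise $Q_n$ by gluing $s_w^4\star X_w$, $|w|=n$, where the $X_w$ are i.i.d.\ with law $\eta$. The tilt of a cell $u$ of depth $k$ is
\[ \tau_u=\sum_{v\in\{0,1\}^{n-k}}s_{uv}\Delta(X_{uv}). \]
Since $\bE[\xi_0^{1/2}+\xi_1^{1/2}]=1$, the martingale $L_n=\sum_{v\in\{0,1\}^n}s_v^2$ converges to a limit $L_\infty$, a.s.\ and in every $L^p$, by \cite[Lemma 4.4]{CRW}. Also $\max_{|w|=n}s_w\to0$ a.s. Given the splits, Lindeberg's theorem shows that $\tau_\emptyset$ is asymptotically centred normal with variance $\sigma_*^2L_\infty$. The same holds when $\eta$ is the law of $Q^*$, so by Theorem \ref{fix} the limiting law is that of $Z_U$.

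To verify \eqref{mesh}, fix $\varepsilon\in(0,1)$ and put $Y_w=\diam X_w$. As $\sum_{|w|=n}s_w^4=1$, the tail condition gives $\bP(\max_ws_wY_w>\varepsilon)\to0$. We may therefore replace $s_w\Delta(X_w)$ by
\[ T_w=s_w\Delta(X_w)\mathbf 1\{s_wY_w\le\varepsilon\}, \]
and $\tau_u$ by the corresponding sum $\tau'_u$. We have $|\Delta(X_w)|\le Y_w$, as well as $\bE[Y_w;Y_w>x]\le Cx^{-3}$ and $\bE[Y_w^8;Y_w\le x]\le Cx^4$. Here and below, $C$ depends only on $\eta$. Given the splits, it follows that
\[ |\bE T_w|\le C\varepsilon^{-3}s_w^4,\qquad\bE T_w^2\le Cs_w^2,\qquad\bE T_w^8\le C\varepsilon^4s_w^4. \]
Rosenthal's inequality gives, with sums over $v\in\{0,1\}^{n-k}$,
\[ \bE[|\tau'_u|^8\mid\cF_n]\le C\varepsilon^{-24}s_u^8+C\Big(\sum_vs_{uv}^2\Big)^4+C\varepsilon^4\sum_vs_{uv}^4. \]
Sum over $|u|=k$, and use \eqref{sum8}, $\sup_j\bE[L_j^4]<\infty$ and $\bE[\xi_0+\xi_1]=2/3$. This yields
\[ \Big\|\max_{|u|=k}|\tau'_u|\Big\|_8\le C\varepsilon^{-3}(3/5)^{k/8}+C\varepsilon^{1/2}(2/3)^{(n-k)/8}. \]
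The labels of the tips $b(0)$ of a cell $u$ and of one of its children differ by $0$ or $\tau_{u0}$. So \eqref{diam} shows that, on the event $\{\max_ws_wY_w\le\varepsilon\}$,
\[ R_{n,m}\le12\varepsilon+6\sum_{k=m+1}^n\max_{|u|=k}|\tau'_u|. \]
The right-hand side has $L^8$-norm at most $C\varepsilon^{1/2}+C\varepsilon^{-3}(3/5)^{m/8}$. Letting $n\to\infty$, then $m\to\infty$, and then $\varepsilon\to0$ proves \eqref{mesh}. Theorem \ref{transfer} and the continuity of $\cl$ give both convergences.

Each $\eta^*_\sigma$ is a fixpoint in $\mathcal P_4$, by Theorem \ref{fix}. Conversely, a fixpoint in $\mathcal P_4$ satisfies $\bE[\Delta]=\bE[\xi_0^{1/4}+\xi_1^{1/4}]\,\bE[\Delta]=\frac43\bE[\Delta]$, so its tilt is centred. If the tilt vanished a.s., then \eqref{diam} would give $\diam Q_n\le6\max_ws_wY_w\to0$ in probability, which is impossible for a fixpoint. So the tilt has a variance $\sigma^2>0$, and attraction shows that the fixpoint is $\eta^*_\sigma$.
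\end{proof}

\begin{proof}[Proof of Theorem \ref{donsker}]
There are $\binom{2n-2}{n-1}$ marked trees with $n$ non-root leaves, and each has $2n-1$ edges. For $n\ge2$, choose a second non-root leaf uniformly, and cut at the branch point of the root and the two chosen leaves. This is a bijection onto the triples of marked trees whose leaf numbers satisfy $n_0+n_1+n_2=n+1$, together with a choice of left or right. Given their sizes, the three trees are therefore independent and uniform, and the coin is fair and independent.

The sizes have probabilities proportional to $\prod_i\binom{2n_i-2}{n_i-1}$. So $(n_i-1)_{0\le i\le2}$ counts the colours in $n-2$ draws from a P\'olya urn with initial weights $(\frac12,\frac12,\frac12)$. The mass fractions $(2n_i-1)/(2n-1)$ thus converge in distribution to ${\rm Dir}(\frac12,\frac12,\frac12)$. By Lemma \ref{chains}(iii), the variables
\[ Q_{n-1}=\sigma^{-1}(8n-4)^{-1/4}G_n,\qquad n\ge1, \]
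satisfy Assumption (A).

The height of the marked leaf, divided by $\sqrt{2n-1}$, converges in distribution to $2\ee_U$, see \cite{A93}. The central limit theorem then gives $\Delta(Q_n)\to Z_U$ in distribution. The vertex labels form a random walk indexed by a conditioned critical binary Galton--Watson tree, with centred steps whose tail is $o(x^{-4})$. By the theorem of Janson and Marckert \cite{JM}, these labels, read along the tour, interpolated linearly and divided by $n^{1/4}$, are tight in $C([0,1])$. The largest diameter of the $2n-1$ quadrilaterals is $o(n^{1/4})$ in probability.

A cell of depth $m$ occupies two intervals of the tour. Each contains a visit to the root of the cell, and their total relative length is the mass of the cell. The largest of these masses tends to zero in probability as $n\to\infty$ and then $m\to\infty$. So \eqref{diam} gives \eqref{mesh}, and Theorem \ref{transfer} applies.
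\end{proof}

\end{document}
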